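\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[\'Etale parametrizations by affine spaces]{\'Etale parametrizations by affine spaces: cubic threefolds and complete intersections}
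\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which unirational varieties can be parametrized by an affine space with neither base points nor ramification. We construct an \'etale morphism from $\A^{3}$ to $\SL_{2}$ and deduce that every smooth cubic hypersurface of dimension $n\geq3$ is covered by the images of finitely many \'etale morphisms from $\A^{n}$. In particular, the \'etale form of the L\"uroth problem has a negative answer in dimension three. We also show that every smooth complete intersection whose dimension is large with respect to its multidegree receives an \'etale morphism from an affine space.
\end{abstract}

\maketitle

\section*{Introduction}

A complex algebraic variety $X$ of dimension $n$ is \emph{unirational} if there is a dominant rational map $\A^{n}\dashrightarrow X$. How regular such a parametrization can be made is a question which has been much studied in connection with Oka theory. Forstneri\v{c} \cite[Theorem 1.6]{Fo17} proved that a compact algebraically subelliptic manifold is the image of a morphism from $\A^{n}$; see also \cite{Ku22}. By a theorem of Kaliman and Zaidenberg \cite{KZ24}, this applies to all smooth cubic hypersurfaces of dimension at least two. These results remove the base points of a parametrization, but they do not remove its ramification. Ramification is a serious issue for holomorphic maps too. The existence of a locally biholomorphic map $\CC^{n}\to X$ is a necessary condition for the Oka principle with approximation for submersions to $X$ from Stein manifolds of dimension $n$, and for $n\geq2$ the examples of targets given in \cite{Fo04} all require sources of larger dimension.

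A rational variety has an obvious candidate for an unramified parametrization, namely a chart isomorphic to $\A^{n}$, when there is one. An unramified parametrization of an irrational variety must instead have degree at least two, and all the ramification of the corresponding field extension must lie at infinity. That this can happen with target $\A^{n}$ is the content of Alp\"oge's recent counterexample to the Jacobian conjecture, see \cite[Appendix A]{vD26}. We use the following terminology.

\begin{defn*}
A variety $X$ of dimension $n$ is \emph{\'etale unirational} if there exists an \'etale morphism $\A^{n}\to X$. A polynomial map $f:\A^{N}\to\A^{r}$ is \emph{\'etale rectifiable} if there exists an \'etale morphism $\Psi:\A^{N}\to\A^{N}$ such that
\[
f\circ\Psi(x_{1},\ldots,x_{N})=(x_{1},\ldots,x_{r}).
\]
\end{defn*}

The \'etale form of the L\"uroth problem asks whether an \'etale unirational variety is rational. The answer is positive in dimensions one and two, by the theorems of L\"uroth and Castelnuovo. In dimension three, the first case to consider is that of a smooth cubic threefold, which is unirational but not rational \cite{CG72}. We know of no earlier example of an irrational threefold receiving an \'etale morphism from $\A^{3}$. Our first result settles the question, together with the case of cubics of every higher dimension (see Theorem \ref{thm:cubic}).

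\begin{thm*}
Let $X\subset\PP^{n+1}$ be a smooth cubic hypersurface of dimension $n\geq3$. Then every point of $X$ lies in the image of an \'etale morphism $\A^{n}\to X$ of degree $16$.
\end{thm*}

The proof has two parts. We observe that the classical double cover of $X$ attached to a line contains $\SL_{2}\times\A^{n-3}$ in its \'etale locus. We then show that $\SL_{2}$ is \'etale unirational, and more precisely that the determinant of $2\times2$ matrices is \'etale rectifiable. For this we use an \'etale endomorphism of $\A^{4}$ due to Harish, see \cite[\S 2]{Fon26}, obtained by marking a simple root of a binary quartic. The new point is that it pulls back a suitable nondegenerate quadratic form to a coordinate.

The determinant is the first instance of a general phenomenon. We prove in Theorem \ref{thm:rect} that any polynomial map is \'etale rectifiable as soon as its leading forms are nonsingular in sufficiently high codimension, the bound depending only on the degrees. This has the following consequence (see Corollary \ref{cor:ci}).

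\begin{cor*}
For every multidegree $\mathbf{d}=(d_{1},\ldots,d_{r})$ there is an integer $s(\mathbf{d})$ such that every smooth complete intersection of multidegree $\mathbf{d}$ and dimension at least $s(\mathbf{d})$ in a projective space is \'etale unirational.
\end{cor*}

Ordinary unirationality in large dimension goes back to Morin and Predonzan for general complete intersections. It is due to Harris, Mazur and Pandharipande \cite{HMP98} for all smooth hypersurfaces; see \cite{ER24} for complete intersections. As in these works, we lower the degree by means of linear subspaces. The base changes which produce these subspaces are ramified, and our task is to replace them by \'etale ones. We make no attempt to optimize $s(\mathbf{d})$. We also do not claim surjectivity: each of our parametrizations of a cubic omits a quadric section.

Section \ref{sec:1} collects the facts on torsors, coordinates and marked roots that we need. The determinant is treated in Section \ref{sec:2}, and polynomials in many variables in Section \ref{sec:3}. The statements on projective varieties are deduced in Section \ref{sec:4}. The result on cubics does not depend on Section \ref{sec:3}.

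\section{\label{sec:1}Torsors, coordinates and marked roots}

All varieties are irreducible and defined over $\CC$. The degree of an \'etale morphism between varieties is that of the extension of function fields.

\subsection{Two classical facts}

Products of \'etale unirational varieties are \'etale unirational, and so is the target of an \'etale morphism whose source is \'etale unirational. The property also passes to certain torsors.

\begin{lem}
\label{lem:torsor}Let $B$ be an \'etale unirational variety and let $E\to B$ be a torsor either under a vector bundle or under $\SL_{m}$. In the second case, assume that $\SL_{m}$ is \'etale unirational. Then $E$ is \'etale unirational.
\end{lem}

\begin{proof}
Choose an \'etale morphism $\A^{n}\to B$. By the Quillen--Suslin theorem \cite{Qu76}, vector bundles on $\A^{n}$ are trivial. Hence so are $\SL_{m}$-torsors and, since $\A^{n}$ is affine, torsors under vector bundles. Thus $E\times_{B}\A^{n}$, which is \'etale over $E$, is an affine space or is isomorphic to $\A^{n}\times\SL_{m}$.
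\end{proof}

The next criterion goes back to Russell \cite{Ru76}. A variant is applied to marked root maps in \cite[\S 3]{Fon26}.

\begin{lem}
\label{lem:coord}Let $R$ be a noetherian domain, let $y\in R$ be nonzero, and let $h\in R[\sigma]$ be congruent modulo $y$ to $h_{0}+u\sigma$, where $h_{0},u\in R$ and $u$ is invertible modulo $y$. Let $\tau=y^{m}\theta+h(\sigma)$ for some $m\geq1$. Then $R[\sigma,\theta]=R[\tau,\tau']$ for some $\tau'$.
\end{lem}

\begin{proof}
The endomorphism $\sigma\mapsto h$ of $(R/y^{m})[\sigma]$ is surjective modulo the nilpotent element $y$. So it is surjective, hence bijective. Let $\tilde{h}\in R[\sigma]$ represent its inverse. Then $\tau'=y^{-m}(\tilde{h}(\tau)-\sigma)$ belongs to $R[\sigma,\theta]$, and the elements
\[
\sigma=\tilde{h}(\tau)-y^{m}\tau',\qquad\theta=y^{-m}\bigl(\tau-h(\tilde{h}(\tau)-y^{m}\tau')\bigr)
\]
belong to $R[\tau,\tau']$.
\end{proof}

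\subsection{Recollection on marked roots of binary cubics}

Let $\mu:\PP^{1}\times\mathrm{Sym}^{2}\PP^{1}\to\mathrm{Sym}^{3}\PP^{1}\simeq\PP^{3}$ be the addition of divisors, and let $\Pi\subset\PP^{3}$ be a plane which is tangent, but not osculating, to the small diagonal. In the geometric form due to Jiang, Alp\"oge's theorem says that the complement of $\mu^{-1}(\Pi)$ and of the ramification divisor of $\mu$ is isomorphic to $\A^{3}$ \cite[Theorem A.2]{vD26}. The resulting \'etale morphism $\A^{3}\to\PP^{3}\setminus\Pi\simeq\A^{3}$ omits the points of the small diagonal. Placing one of these at the origin and taking products with affine spaces, we obtain:

\begin{lem}
\label{lem:punctured}For every $m\geq3$, the variety $\A^{m}\setminus\{0\}$ is \'etale unirational.
\end{lem}

\subsection{\label{subsec:quartic}Marked roots of binary quartics}

We now describe Harish's map \cite[\S 2]{Fon26} in dimension four, with a normalization suited to our purpose. We write a binary quartic as $P=\sum_{i=0}^{4}p_{i}S^{i}T^{4-i}=(p_{0},\ldots,p_{4})$, and we consider the affine hyperplane
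\[
H=\{P\mid p_{1}=p_{0}+1\}\simeq\A^{4}.
\]
Let $R=\CC[x,u]$ and put
\[
y=1+xu,\qquad v=\tfrac{1}{2}+2u,\qquad q_{0}=1-xv,\qquad q_{1}=(1+u)q_{0}-v.
\]
Then $(x+y)q_{0}-xq_{1}=q_{0}+xv=1$. Modulo $x^{2}$, we have $q_{0}y^{3}+q_{1}xy^{2}\equiv1+x(1+4u-2v)=1$. So there is $q_{2}\in R$ with $q_{0}y^{3}+q_{1}xy^{2}+q_{2}x^{2}=1$. The forms
\[
L=yS-xT,\qquad Q=q_{0}T^{3}+q_{1}ST^{2}+q_{2}S^{2}(T-uS)
\]
therefore satisfy $Q(x,y)=1$ and $LQ\in H(R)$. The two quartics
\begin{equation}
\begin{aligned}A&=L^{2}S^{2}=(0,\;0,\;x^{2},\;-2xy,\;y^{2}),\\
B&=L^{2}T\bigl((x+2y)S+xT\bigr)=(x^{3},\;x^{3},\;-xy(2x+3y),\;y^{2}(x+2y),\;0)
\end{aligned}
\label{eq:AB}
\end{equation}
satisfy $p_{1}=p_{0}$, so we get a morphism
\[
\Psi:\A^{4}\to H,\qquad(x,u,\alpha,\beta)\mapsto LQ+\alpha A+\beta B.
\]

\begin{prop}
\label{prop:Harish}The morphism $\Psi$ is \'etale. A quartic $P\in H$ with four distinct roots and with $p_{0}\neq0$ has exactly $8$ preimages.
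\end{prop}

\begin{proof}
Let $M$ be the smooth fivefold of triples $(x,y,Q')$, where $(x,y)\in\A^{2}$ and $Q'$ is a binary cubic with $Q'(x,y)=1$. The morphism $\pi:(x,y,Q')\mapsto(yS-xT)Q'$ from $M$ to the space of all quartics is \'etale. Indeed, the two factors are coprime, so a tangent vector killed by $d\pi$ has the form $\lambda(x,y,-Q')$. The derivative of $Q'(x,y)$ along this vector is $3\lambda-\lambda$, whence $\lambda=0$.

Over $x\neq0$, we can take $(x,y)$ as coordinates instead of $(x,u)$. A cubic $Q'$ with $Q'(x,y)=1$ is uniquely of the form $Q+L(s_{0}T^{2}+s_{1}ST+s_{2}S^{2})$, and the equation $LQ'\in H$ reads $xs_{1}=(x+2y)s_{0}$. Setting $\alpha=s_{2}$ and $\beta=s_{0}/x$ identifies the restriction of $\Psi$ to $\{x\neq0\}$ with that of $\pi^{-1}(H)\to H$. So $\Psi$ is \'etale there.

Along $x=0$ we have $dp_{0}=-dx$, and the restrictions of the other coordinates of $H$ are
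\[
p_{2}=\tfrac{1}{2}-u,\qquad p_{3}=q_{2}(0,u)+2\beta,\qquad p_{4}=-uq_{2}(0,u)+\alpha.
\]
So $\Psi$ is \'etale along $x=0$ as well. Finally, if $p_{0}\neq0$, then all preimages of $P$ lie in $\{x\neq0\}$. Rescaling a representative $(x,y)$ of a simple root by $\lambda$ multiplies $(P/L)(x,y)$ by $\lambda^{2}$. Thus each simple root contributes two preimages.
\end{proof}

\section{\label{sec:2}The determinant as an \'etale coordinate}

We identify $H$ with the space of $2\times2$ matrices through the formula
\[
P=\begin{pmatrix}T^{2} & S^{2}\end{pmatrix}\begin{pmatrix}a & b\\
c & d
\end{pmatrix}\begin{pmatrix}T(S+T)\\
S^{2}
\end{pmatrix}-T^{4},
\]
that is, $(a,b,c,d)=(p_{1},p_{2}-p_{3},p_{3},p_{4})$. The determinant becomes the function
\[
\Delta(P)=p_{1}p_{4}-p_{2}p_{3}+p_{3}^{2}.
\]
With this choice, the matrices in $\SL_{2}$ whose quartic vanishes at a given general point of $\PP^{1}$ form a two-sided translate of the affine plane $\{a=1\}\subset\SL_{2}$. Marking a root thus amounts to choosing a plane in a one-parameter family which sweeps out $\SL_{2}$.

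\begin{thm}
\label{thm:det}The polynomial $\Delta\circ\Psi$ is a coordinate of $\A^{4}$. Hence $ad-bc$ is \'etale rectifiable, and there is an \'etale morphism $\A^{3}\to\SL_{2}$ of degree $8$.
\end{thm}

\begin{proof}
We keep the notation of \S\ref{subsec:quartic}. Write $y(x+y)=1+x\kappa$ with $\kappa\in R$, and let
\[
N=y(x+y)A+xB,\qquad E=\kappa A+B.
\]
This change of basis has determinant $1$. So $\alpha A+\beta B=\sigma E+\theta N$, where $R[\sigma,\theta]=R[\alpha,\beta]$. From (\ref{eq:AB}) we obtain
\[
N=(x^{4},\;x^{4},\;-x^{2}y(x+2y),\;-x^{2}y^{2},\;y^{3}(x+y)).
\]
It follows that $\Delta(N)=x^{4}y^{3}\bigl((x+y)-(x+2y)+y\bigr)=0$ and that, for every quartic $P$,
\begin{align*}
\Delta(P+\theta N)-\Delta(P) & =\theta\bigl(p_{1}y^{3}(x+y)+p_{2}x^{2}y^{2}+p_{3}x^{3}y+p_{4}x^{4}\bigr)\\
 & =\theta\bigl(P(x,y)+(p_{1}-p_{0})y^{4}\bigr).
\end{align*}
The quartic $P=LQ+\sigma E$ vanishes at $(x,y)$ and belongs to $H$. Therefore
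\[
\Delta\circ\Psi=y^{4}\theta+h(\sigma),\qquad\text{where }h(\sigma)=\Delta(LQ+\sigma E).
\]

We now compute modulo $y$. There $x$ is invertible, with $u\equiv\kappa\equiv-x^{-1}$, and $L\equiv-xT$. Since $Q(x,y)=1$, the coefficient of $S^{3}$ in $Q$ is congruent to $x^{-3}$. So $LQ$ has $p_{4}\equiv0$ and $p_{3}\equiv-x^{-2}$, while $E\equiv(x^{3},x^{3},-x,0,0)$ by (\ref{eq:AB}). Only the term $-p_{2}p_{3}$ of $\Delta$ then depends on $\sigma$, and
\[
h(\sigma)\equiv h(0)-x^{-1}\sigma\equiv h(0)+u\sigma\pmod y.
\]
By Lemma \ref{lem:coord}, $\tau=\Delta\circ\Psi$ is part of a coordinate system $(x,u,\tau,\tau')$ of $\A^{4}$.

The base change of $\Psi$ to $\SL_{2}=\{\Delta=1\}$ is thus an \'etale morphism with source $\{\tau=1\}\simeq\A^{3}$. The diagonal matrix with entries $2$ and $\frac{1}{2}$ corresponds to $\frac{1}{2}S^{4}+2ST^{3}+T^{4}$, which has four distinct roots and $p_{0}\neq0$. The same holds for a general point of $\SL_{2}$, so the degree is $8$ by Proposition \ref{prop:Harish}.
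\end{proof}

\begin{cor}
\label{cor:SL}The group $\SL_{m}$ is \'etale unirational for every $m\geq2$.
\end{cor}

\begin{proof}
For $m\geq3$, the first column defines a torsor $\SL_{m}\to\A^{m}\setminus\{0\}$ under $\mathbb{G}_{a}^{m-1}\rtimes\SL_{m-1}$. It factors as a torsor under a vector bundle followed by an $\SL_{m-1}$-torsor. We conclude by induction from Theorem \ref{thm:det} and Lemmas \ref{lem:torsor} and \ref{lem:punctured}.
\end{proof}

\begin{example}
The number of variables in Theorem \ref{thm:det} cannot be lowered to three unless the Jacobian conjecture fails in the plane. Indeed, if $x_{1}x_{2}-x_{3}^{2}$ were \'etale rectifiable on $\A^{3}$, there would be an \'etale morphism from $\A^{2}$ to the smooth locus $(\A^{2}\setminus\{0\})/\{\pm1\}$ of the quadric cone. It would lift to an \'etale endomorphism of $\A^{2}$ omitting the origin.
\end{example}

\section{\label{sec:3}\'Etale rectification of polynomials in many variables}

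We first show that additional variables allow one to replace a smooth base change by an \'etale one. We use this to rectify polynomials whose coefficients are independent variables, and then reduce the general case to that one.

\subsection{From smooth to \'etale base changes}

\begin{lem}
\label{lem:stable}Let $\varphi:W\to U$ be a smooth morphism between smooth varieties, where $W$ is \'etale unirational. Then there exist integers $m,j$ and morphisms $\omega:\A^{m}\to W$ and $\zeta:\A^{m}\to\A^{j}$ such that $(\varphi\circ\omega,\zeta):\A^{m}\to U\times\A^{j}$ is \'etale.
\end{lem}

\begin{proof}
We may assume that $W$ is an affine space. Let $Z=W\times\PP^{3}$, let $\mathcal{T}$ be the relative tangent bundle of $Z\to U$, and let $e\geq3$ be its rank. Put $\mathcal{E}=\cO(2)^{\oplus e}$, where $\cO(2)$ is pulled back from $\PP^{3}$. Let $V\simeq\A^{j}$ be the space of sections of $\mathcal{E}$ which have degree at most one in the coordinates of $W$. These sections generate the $1$-jets of $\mathcal{E}$ at every point of $Z$. Consider
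\[
I=\{(z,s)\in Z\times V\mid s(z)=0\text{ and }d_{z}s:\mathcal{T}_{z}\to\mathcal{E}_{z}\text{ is bijective}\}.
\]
The projection $I\to U\times V$ is \'etale by the Jacobian criterion, and its first component factors through $\varphi$. It is thus enough to prove that $I$ is \'etale unirational.

Taking the differential and then its determinant gives morphisms over $Z$
\[
I\longrightarrow\mathrm{Isom}(\mathcal{T},\mathcal{E})\longrightarrow D=\mathrm{Isom}(\det\mathcal{T},\det\mathcal{E}).
\]
The first is a torsor under the pull-back of a vector bundle, namely the kernel of the surjection from $V\otimes\cO_{Z}$ to the bundle of relative $1$-jets of $\mathcal{E}$. The second is an $\SL_{e}$-torsor. Since $\mathrm{Pic}(W)=0$, we have $\det\mathcal{T}\simeq\cO(4)$. So $D$ is the complement of the zero section in $\cO(2e-4)$, and as $2e-4>0$,
\[
D\simeq W\times(\A^{4}\setminus\{0\})/\mu_{2e-4}.
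\]
This variety is \'etale unirational by Lemma \ref{lem:punctured}. Hence so is $I$, by Lemma \ref{lem:torsor} and Corollary \ref{cor:SL}.
\end{proof}

\subsection{Polynomials with independent coefficients}

For a sequence $\mathbf{e}=(e_{1},\ldots,e_{r})$ of positive integers, let $\cP(\mathbf{e},k)$ be the vector space of polynomial maps $P=(P_{1},\ldots,P_{r}):\A^{k}\to\A^{r}$ with $P(0)=0$ and $\deg P_{i}\leq e_{i}$. The next proposition rectifies the evaluation map $(P,p)\mapsto P(p)$, in a way which will allow us to add arbitrary constant terms afterwards.

\begin{prop}
\label{prop:universal}For every $\mathbf{e}$ there exist integers $k,j,m$, a morphism $c:\A^{m}\to\A^{r}$ and an \'etale morphism
\[
\Phi:\A^{m}\times\A^{r}\to\cP(\mathbf{e},k)\times\A^{j}\times\A^{k},\qquad(b,t)\mapsto(P_{b},z(b),p(b,t)),
\]
whose first two components do not depend on $t$, such that $P_{b}(p(b,t))=t+c(b)$.
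\end{prop}

\begin{proof}
We argue by induction on $\sum e_{i}$. If all $e_{i}$ equal $1$, take $k=r+1$, so that $\cP(\mathbf{e},k)$ is the space of $r\times(r+1)$ matrices. Deleting the last row defines a smooth morphism $\SL_{r+1}\to\cP(\mathbf{e},k)$. By Corollary \ref{cor:SL} and Lemma \ref{lem:stable}, there is an \'etale morphism $a\mapsto(P_{a},z(a))$ from an affine space to $\cP(\mathbf{e},k)\times\A^{j}$, together with a lift $g(a)\in\SL_{r+1}$ of $P_{a}$. It suffices to put $b=(a,t')$, with $t'\in\A^{1}$, and $p=g(a)^{-1}(t,t')$.

Now assume that $e_{1}\geq2$. Let $k'$, $j'$ and $\Phi'$ be given by the induction hypothesis for $\mathbf{e}'=(e_{1}-1,e_{2},\ldots,e_{r})$. Let $l$ be the dimension of the space of forms of degree $e_{1}-1$ in $k'$ variables. Put $k''=l+1$ and $k=k'+k''$, and write $p=(p',p'')$ accordingly. We have $\cP(\mathbf{e},k)=\cS\times\cP(\mathbf{e}',k)$, where $\cS$ is the space of forms of degree $e_{1}$ in $p$.

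\emph{Step 1: a linear subspace on which the leading form vanishes.} Let $\cS_{0}\subset\cS$ be the subspace of forms $G$ with $G(p',0)=0$. Let $\cS_{0}^{\circ}\subset\cS_{0}$ be the open subset where the $k''$ forms $\partial G/\partial p_{i}''(p',0)$ span all forms of degree $e_{1}-1$ in $p'$. We claim that
\[
\cS_{0}^{\circ}\times\Hom(\CC^{k'},\CC^{k''})\to\cS,\qquad(G,M)\mapsto G(p',p''-Mp')
\]
is smooth. It is equivariant under the additive group $\Hom(\CC^{k'},\CC^{k''})$, so we may check this at $M=0$. There the image of the differential contains $\cS_{0}$. Modulo $\cS_{0}$, a tangent vector $\dot{M}$ is sent to $-\sum_{i}(\dot{M}p')_{i}\,\partial G/\partial p_{i}''(p',0)$, and every form of degree $e_{1}$ in $p'$ arises in this way. This proves the claim.

The variety $\cS_{0}^{\circ}$ is the product of an affine space with the variety of $l\times(l+1)$ matrices of rank $l$. It therefore receives a smooth morphism from the product of an affine space with $\SL_{l+1}$. Lemma \ref{lem:stable} now provides an \'etale morphism $\A^{m_{0}}\to\cS\times\A^{j_{0}}$, $a\mapsto(G_{a},z_{0}(a))$, and a morphism $a\mapsto M_{a}$ such that $G_{a}(p',M_{a}p')=0$.

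\emph{Step 2: lowering the degree.} Let $\gamma_{a}(p',p'')=(p',p''+M_{a}p')$. The morphism
\begin{align*}
Y=\A^{m_{0}}\times\cP(\mathbf{e}',k)\times\A^{k} & \longrightarrow\bigl(\cS\times\cP(\mathbf{e}',k)\bigr)\times\A^{j_{0}}\times\A^{k},\\
(a,P',p) & \longmapsto\bigl((G_{a},P'\circ\gamma_{a}^{-1}),\;z_{0}(a),\;\gamma_{a}(p)\bigr)
\end{align*}
is \'etale. It pulls back the evaluation map to
\begin{equation}
P'(p)+\bigl(G_{a}(\gamma_{a}(p)),0,\ldots,0\bigr).\label{eq:eval}
\end{equation}
The form $G_{a}\circ\gamma_{a}$ vanishes for $p''=0$, so its degree in $p'$ is at most $e_{1}-1$. Write $P'=P'(\cdot,0)+P''$, where $P''$ collects the monomials involving $p''$, and put $w=(a,P'',p'')$. Viewed as a polynomial in $p'$, the expression (\ref{eq:eval}) equals $c_{0}(w)+\tilde{P}(p')$. Here $\tilde{P}\in\cP(\mathbf{e}',k')$ is the sum of $P'(\cdot,0)$ and of a term depending only on $w$. Consequently $(w,\tilde{P},p')$ is a coordinate system on $Y$, and $a$ and $P'$ depend only on $(w,\tilde{P})$.

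Take the product of the above morphism with the identity of $\A^{j'}$, with coordinates $z'$, and substitute $\Phi'$ for $(\tilde{P},z',p')$, leaving $w$ unchanged. The resulting morphism has the required properties, with $j=j_{0}+j'$.
\end{proof}

\subsection{Forms which are nonsingular in high codimension}

Let $F=(F_{1},\ldots,F_{r})$ be forms of positive degrees $d_{1},\ldots,d_{r}$ on $\CC^{N}$. Following Birch \cite{Bi62}, we measure their singularities by
\[
\nu(F)=\min_{G}\;\mathrm{codim}_{\CC^{N}}\{dG=0\},
\]
where $G$ runs over the nontrivial linear combinations of forms $F_{i}$ of one and the same degree. The empty set has infinite codimension. For $\deg G\geq2$ the locus $\{dG=0\}$ is a cone, and its intersection with a linear subspace $\Lambda$ is contained in $\{d(G|_{\Lambda})=0\}$. It follows that
\begin{equation}
\nu(F)\geq\nu(F|_{\Lambda}).\label{eq:restrict}
\end{equation}

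The following lemma is a version of the universality of forms of high rank \cite{KaZi20,BDDE22}. We include a short proof of the form we need.

\begin{lem}
\label{lem:universal}Assume that $\max d_{i}\geq2$. Fix $K\geq1$, and let $\mathcal{F}$ $($resp. $\mathcal{F}')$ be the space of $r$-tuples of forms of degrees $d_{i}$ $($resp. $d_{i}-1)$ on $\CC^{K}$. If $\nu(F)\geq\dim\mathcal{F}+\dim\mathcal{F}'$, then every element of $\mathcal{F}$ equals $F\circ\phi$ for some injective linear map $\phi:\CC^{K}\to\CC^{N}$.
\end{lem}

\begin{proof}
Let $\mathcal{H}=\Hom(\CC^{K},\CC^{N})$ and let $\rho:\mathcal{H}\to\mathcal{F}$ be the map $\phi\mapsto F\circ\phi$. Its differential at $\phi$ is surjective whenever the tuples $(\partial_{w}F_{i}\circ\phi)_{i}$, for $w\in\CC^{N}$, span $\mathcal{F}'$. So $\rho$ is smooth outside the projection of the closed set $Z$ of pairs $([c],\phi)$, where $c$ is a nonzero linear form on $\mathcal{F}'$ annihilating all these tuples.

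We claim that each fiber $Z_{c}\subset\mathcal{H}$ has codimension at least $\nu(F)$. Let $([c],\phi)\in Z$. Write $c=(c_{i,\alpha})$ in the basis dual to the monomials, where $|\alpha|=d_{i}-1$, and let $v_{1},\ldots,v_{K}$ be the columns of $\phi$. Choose positive integers $a_{1},\ldots,a_{K}$ for which the numbers $a\cdot\alpha$ distinguish these multi-indices. The action of $\CC^{*}$ given by $v_{l}\mapsto\lambda^{a_{l}}v_{l}$ and $c_{i,\alpha}\mapsto\lambda^{-a\cdot\alpha}c_{i,\alpha}$ preserves $Z$. As $\lambda\to0$, our point tends to $([c^{\circ}],0)\in Z$, where $c^{\circ}$ involves a single multi-index $\alpha$. By semicontinuity of fiber dimension, $\dim_{\phi}Z_{c}\leq\dim Z_{c^{\circ}}$.

The form $G=\sum_{i}c_{i,\alpha}^{\circ}F_{i}$ is a nontrivial combination of degree $|\alpha|+1$, and it is nonzero because $\nu(F)>0$. We have $\alpha\neq0$, since otherwise $Z_{c^{\circ}}$ would be empty. Thus $Z_{c^{\circ}}$ is a cone. Its intersection with the subspace $\{v_{1}=\cdots=v_{K}\}\simeq\CC^{N}$ is $\{dG=0\}$, and the claim follows.

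The non-smooth locus of $\rho$ therefore has codimension at least $\nu(F)-\dim\mathcal{F}'+1>\dim\mathcal{F}$. On the other hand, every nonempty fiber of $\rho$ has codimension at most $\dim\mathcal{F}$. So $\rho$ is smooth at some point of $\rho^{-1}(0)$, and its image contains a neighborhood of $0$. By rescaling $\phi$, we see that $\rho$ is surjective. Finally, $N\geq\nu(F)\geq\dim\mathcal{F}+K$. Hence the non-injective maps, which have codimension $N-K+1$ in $\mathcal{H}$, contain no fiber of $\rho$.
\end{proof}

\begin{thm}
\label{thm:rect}For every sequence $\mathbf{d}=(d_{1},\ldots,d_{r})$ of positive integers there is an integer $s(\mathbf{d})\geq1$ with the following property. Let $f=(f_{1},\ldots,f_{r}):\A^{N}\to\A^{r}$ be a polynomial map with $\deg f_{i}=d_{i}$, whose leading forms $F$ satisfy $\nu(F)\geq s(\mathbf{d})$. Then $f$ is \'etale rectifiable.
\end{thm}

\begin{proof}
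We use induction on $d=\max d_{i}$, for all $r$ at once. For $d=1$ we take $s(\mathbf{d})=1$. Let $d\geq2$, and order the $f_{i}$ so that $d_{i}\geq2$ exactly for $i\leq r_{0}$. Let $k$, $j$ and $\Phi$ be given by Proposition \ref{prop:universal} for $\mathbf{e}=(d_{1}-1,\ldots,d_{r_{0}}-1)$.

Let $J$ be the set of pairs $(i,\alpha)$ with $\alpha\in\mathbb{Z}_{\geq0}^{k}$ such that either $i\leq r_{0}$ and $1\leq|\alpha|\leq d_{i}-1$, or $i>r_{0}$ and $\alpha=0$. The sequence $\mathbf{d}'=(d_{i}-|\alpha|)_{(i,\alpha)\in J}$ has maximum $d-1$. Choose forms $G_{i,\alpha}(v)$ of these degrees in $K'\geq|J|+j$ variables $v$, with $\nu\bigl((G_{i,\alpha})_{J}\bigr)\geq s(\mathbf{d}')$. Sums of powers in pairwise disjoint and sufficiently large sets of variables will do. Put
\[
G_{i}(p,v)=\sum_{\alpha:\,(i,\alpha)\in J}p^{\alpha}G_{i,\alpha}(v),\qquad p\in\CC^{k}.
\]
We define $s(\mathbf{d})$ to be the bound of Lemma \ref{lem:universal} for $K=k+K'$.

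If $\nu(F)\geq s(\mathbf{d})$, that lemma gives linear coordinates $(p,v,v')$ on $\A^{N}$ such that $F_{i}(p,v,0)=G_{i}(p,v)$. Expand $f_{i}=\sum_{\alpha}p^{\alpha}f_{i,\alpha}(v,v')$. The coefficients with $|\alpha|=d_{i}$ vanish, because $G_{i}(p,0)=0$. For $(i,\alpha)\in J$, the polynomial $f_{i,\alpha}$ has degree $d_{i}-|\alpha|$, and its leading form restricts to $G_{i,\alpha}$ on $\{v'=0\}$. By (\ref{eq:restrict}) and the induction hypothesis, an \'etale endomorphism of $\A^{N-k}$ pulls back these $f_{i,\alpha}$ to distinct coordinates.

Group those with $i\leq r_{0}$ into a point $P\in\cP(\mathbf{e},k)$, and those with $i>r_{0}$ into a point $w\in\A^{r-r_{0}}$. At least $j$ coordinates remain. We denote them by $(z,z')$, with $z\in\A^{j}$. After this \'etale substitution, $f$ takes the form
\[
\bigl(h(P,w,z,z')+P(p),\;w\bigr)
\]
for some polynomial map $h$. Substituting $\Phi(b,t)$ for $(P,z,p)$, which is again \'etale, we obtain
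\[
\bigl(t+c(b)+h(P_{b},w,z(b),z'),\;w\bigr).
\]
A triangular automorphism turns this into the projection to $(t,w)$.
\end{proof}

\section{\label{sec:4}Application: \'etale parametrizations of cubics and complete intersections}

Let $X=\{f=0\}\subset\PP^{n+1}$ be a smooth cubic hypersurface with $n\geq3$. For $\xi\in\CC^{n+2}$ we denote by $\partial_{\xi}f$ the polar quadric of $\xi$. Recall that a line $\ell\subset X$ is \emph{free} if $H^{1}(\ell,\mathcal{N}_{\ell/X}(-1))=0$. By the normal bundle sequence, this means that the restrictions of the $\partial_{\xi}f$ to $\ell$ span all binary quadrics. A free line can therefore be written $\ell=\{y=0\}$ in coordinates $(x_{0},x_{1},y_{0},\ldots,y_{n-1})$ in which
\begin{equation}
f=y_{0}x_{0}^{2}+y_{1}x_{0}x_{1}+y_{2}x_{1}^{2}+x_{0}Q_{0}(y)+x_{1}Q_{1}(y)+C(y),\label{eq:cubic}
\end{equation}
with $Q_{0},Q_{1}$ quadratic and $C$ cubic. The next proposition describes an open subset of the classical parametrization of degree two attached to $\ell$ \cite[Appendix B]{CG72}.

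\begin{prop}
\label{prop:cubic}Every free line $\ell\subset X$ determines an \'etale morphism $\SL_{2}\times\A^{n-3}\to X$ of degree $2$. Its image consists of the points $[\xi]\in X$ such that $\partial_{\xi}f|_{\ell}$ has exactly two zeros, at least one of which lies outside the tangent hyperplane $T_{\xi}X$.
\end{prop}

\begin{proof}
For $\xi=(x,y)$, the restriction $\partial_{\xi}f|_{\ell}$ is the binary quadric $y_{0}S^{2}+y_{1}ST+y_{2}T^{2}$, with discriminant $\delta=y_{1}^{2}-4y_{0}y_{2}$. The scheme $\tilde{X}=\{f=0,\;\delta=1\}\subset\A^{n+2}$ is an \'etale double cover of $X\setminus\{\delta=0\}$. It is irreducible, since $\delta$ is not the square of a linear form.

A binary quadric of discriminant $1$ can be written $(aT-bS)(dS-cT)$ with $ad-bc=1$, uniquely up to $(a,b,c,d)\mapsto(\lambda a,\lambda b,\lambda^{-1}c,\lambda^{-1}d)$. Hence the morphism
\[
\Theta:\SL_{2}\times\A^{n-3}\times\A^{2}\to\{\delta=1\}\subset\A^{n+2}
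\]
which sends $((a,b,c,d),z,(t,\eta))$ to the point
\[
(x_{0},x_{1})=t(a,b)+\eta(c,d),\qquad y=(-bd,\;ad+bc,\;-ac,\;z)
\]
is a $\mathbb{G}_{m}$-torsor. The functions $a,b,\eta$ have weight $1$, and $c,d,t$ have weight $-1$. Put $\alpha=aQ_{0}(y)+bQ_{1}(y)$ and $\beta=cQ_{0}(y)+dQ_{1}(y)$. Since $ax_{1}-bx_{0}=\eta$ and $dx_{0}-cx_{1}=t$, equation (\ref{eq:cubic}) gives
\[
f\circ\Theta=t(\eta+\alpha)+\eta\beta+C(y).
\]
The function $\eta+\alpha$ has weight $1$. So $\Theta$ maps the hypersurface $\{\eta+\alpha=1\}$ isomorphically onto an open subset of $\{\delta=1\}$. The corresponding open subset of $\tilde{X}$ is the graph
\[
\eta=1-\alpha,\qquad t=(\alpha-1)\beta-C(y)
\]
over $\SL_{2}\times\A^{n-3}$. This gives the required morphism.

It remains to describe its image. We have $\eta+\alpha=\partial(f\circ\Theta)/\partial t=\partial_{p}f(\xi)$, where $p=(a,b,0)$ represents one of the two zeros of $\partial_{\xi}f|_{\ell}$. So $\xi\in\tilde{X}$ belongs to our open subset exactly when $[p]\notin T_{\xi}X$. Replacing $\xi$ by $-\xi$ replaces $[p]$ by the other zero.
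\end{proof}

\begin{thm}
\label{thm:cubic}Let $X\subset\PP^{n+1}$ be a smooth cubic hypersurface of dimension $n\geq3$. Every point of $X$ lies in the image of an \'etale morphism $\A^{n}\to X$ of degree $16$. In particular, finitely many such images cover $X$.
\end{thm}

\begin{proof}
Let $[\xi]\in X$. By Euler's formula, the quadric $\partial_{\xi}f$ vanishes at $\xi$, and its differential there is $2\,d_{\xi}f\neq0$. So it is neither zero nor the square of a linear form. Since $\mathrm{Pic}(X)$ is generated by the hyperplane class and $X$ lies on no quadric, the divisor $D$ cut out on $X$ by $\partial_{\xi}f$ is reduced. Being a reduced quadric section, it has an irreducible component $D_{0}$ which is not contained in $T_{\xi}X$.

Lines cover $X$, so free lines exist, and the evaluation morphism from the universal family of free lines to $X$ is smooth \cite[II.3.5.4 and II.3.11]{Ko96}. The inverse image of $D$ in this family is thus reduced, and that of $D_{0}\cap T_{\xi}X$ has codimension at least two. It follows that a general free line $\ell$ meets $D$ in two distinct points and is disjoint from $D_{0}\cap T_{\xi}X$. As $D_{0}$ is ample, one of these two points lies on $D_{0}$, hence outside $T_{\xi}X$.

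By Proposition \ref{prop:cubic}, $[\xi]$ is the image of a point $(g,z)$ under an \'etale morphism $\SL_{2}\times\A^{n-3}\to X$ of degree $2$. After a translation in $\SL_{2}$, we may assume that $g$ lies in the image of the morphism $\A^{3}\to\SL_{2}$ of Theorem \ref{thm:det}. The composition $\A^{3}\times\A^{n-3}\to X$ is as required. The last assertion holds because \'etale morphisms are open.
\end{proof}

\begin{cor}
\label{cor:ci}Every smooth complete intersection $X\subset\PP^{N}$ of multidegree $\mathbf{d}=(d_{1},\ldots,d_{r})$ and dimension $n\geq s(\mathbf{d})$ is \'etale unirational.
\end{cor}

\begin{proof}
Choose the hyperplane at infinity transverse to $X$, and let $f:\A^{N}\to\A^{r}$ be given by the dehomogenized equations of $X$. Their leading forms $F$ define a smooth complete intersection $X_{\infty}\subset\PP^{N-1}$, along which the $dF_{i}$ are linearly independent. For a nontrivial combination $G$ of forms $F_{i}$ of the same degree, the locus $\{dG=0\}\subset\PP^{N-1}$ is thus disjoint from $X_{\infty}$, and so has dimension at most $r-1$. Hence $\nu(F)\geq N-r=n$. By Theorem \ref{thm:rect}, there is an \'etale endomorphism of $\A^{N}$ which pulls $f$ back to a linear projection. Its base change to $f^{-1}(0)=X\cap\A^{N}$ is an \'etale morphism from $\A^{n}$.
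\end{proof}

\begin{example}
A smooth cubic threefold is irrational \cite{CG72}, and a very general one is not even stably rational \cite{EGS25}. By Theorem \ref{thm:cubic}, \'etale unirationality therefore implies neither rationality nor stable rationality for smooth projective threefolds. We do not know whether a smooth cubic threefold is the image of a single \'etale morphism from $\A^{3}$.
\end{example}

\end{document}
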